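\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,enumitem,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\Sc}{\operatorname{Sc}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Dcal}{\mathcal D}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Jcal}{\mathcal J}
\newcommand{\Tcal}{\mathcal T}
\newcommand{\Wcal}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tM}{\widetilde M}
\newcommand{\tX}{\widetilde X}
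\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}}

\begin{document}

\title[A gap for the Yamabe invariant]
{Scalar Curvature, Volumes of Balls, and a Gap for the Yamabe Invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed $n$-manifold, $n\geq3$, and let $g$ be a metric on $M$
with $\Sc_g\geq-1$. We prove that $M$ carries a second metric, of volume at
most $C_n\vol_g(M)$, for which every unit ball in the universal cover has
volume at most $C_n$. We deduce a gap theorem: if the Yamabe invariant of
$M$ exceeds a negative constant depending only on $n$, then $M$ has an open
cover of multiplicity at most $n$ by virtually nilpotent sets, and so has
zero simplicial volume. This extends Gromov's isolation theorem from Ricci
curvature to scalar curvature.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected smooth manifold of dimension $n\geq3$, with
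fundamental group $\Gamma$ and universal cover $\tM$. Its \emph{scalar cost}
is
\[
  \Acal_n(M):=\inf\{\vol_g(M):\Sc_g\geq-1\}
  =\bigl|\min\{\sigma(M),0\}\bigr|^{n/2},
\]
where $\sigma(M)$ is the Yamabe invariant (see \cite[Lemma~2.1]{MZZ}).
Gromov proved two theorems on the simplicial volume $\|M\|$ under a lower
Ricci bound (see \cite[Section~0.5]{Gro82}). The first bounds $\|M\|$ by a
multiple of the volume. The second, the \emph{isolation theorem}, says that
$\|M\|=0$ once the volume is below a dimensional constant.

Gromov conjectured that the first theorem holds for scalar curvature, that
is, $\|M\|\leq c_n\Acal_n(M)$ (see \cite{Gro86}). Ma, Wang, Xie, Yu and Zhu
treated nonnegative scalar curvature when $\tM$ is spin \cite{MWXYZ}. Min,
Zheng and Zhu proved the inequality for K\"ahler surfaces \cite{MZZ}, and
two preprints of OpenAI prove it in general \cite{OAI1,OAI2}.

The isolation theorem for scalar curvature is known in dimension three, by
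Perelman's work, and for K\"ahler surfaces. In the latter case $\|M\|>0$
forces general type, and LeBrun's formula makes $\Acal_4(M)$ a positive
integer multiple of $32\pi^2$ (see \cite[Lemma~3.1]{MZZ}). It does not follow
from the linear inequality, because positive simplicial volumes can be
arbitrarily small in each dimension $n\geq4$ (see \cite{HL}).

There is a parallel, \emph{macroscopic} theory, in which the curvature bound
is replaced by an upper bound on the volumes of unit balls in $\tM$ (see
\cite{Gro86,Gu11,BrS}). Scalar curvature does not control these volumes.
Our main theorem shows that it does so after a change of metric.

\begin{theorem}\label{thm:main}
For every $n\geq3$ there is a constant $C_n$ with the following property. If
$g$ is a metric on $M^n$ with $\Sc_g\geq-1$, then $M$ has a Riemannian metric
$\bar g$ such that
\[
  \vol_{\bar g}(M)\leq C_n\vol_g(M),
  \qquad
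  \vol_{\bar g}B_{\bar g}(x,1)\leq C_n\quad\text{for every }x\in\tM .
\]
\end{theorem}

No orientability, spin or fundamental-group hypothesis is needed. Braun and
Sauer proved that such a bound on unit balls gives
$\|M\|\leq c(n,C_n)\vol_{\bar g}(M)$ (see \cite[Theorem~1.1]{BrS}). Thus
Theorem~\ref{thm:main} implies Gromov's conjecture, and its proof does not
use the theorems of \cite{OAI1,OAI2}. It also gives the isolation theorem.
Call an open set \emph{virtually nilpotent} if the fundamental group of each
of its components has virtually nilpotent image in $\Gamma$.

\begin{theorem}\label{thm:gap}
For every $n\geq3$ there is $\eps_n>0$ such that every $M^n$ with
$\sigma(M)>-\eps_n$ has a cover of multiplicity at most $n$ by virtually
nilpotent open sets.
\end{theorem}

\begin{corollary}\label{cor:gap}
We have $\sigma(M)\leq-\eps_n$ in each of the following cases:
\begin{enumerate}[label=\textup{(\roman*)}]
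\item $M$ is oriented and $\|M\|>0$;
\item $M$ has positive minimal volume entropy;
\item $M$ is aspherical and has a nonzero $L^2$-Betti number, for instance
because $\chi(M)\neq0$.
\end{enumerate}
\end{corollary}

\subsection*{Outline of the proof}

We enlarge $g$ so as to almost minimize the total mass of a measure with
prescribed weighted scalar curvature. A smooth minimizer would have
Bakry--\'Emery Ricci curvature bounded below. We do not construct one.
Instead, two deformations of definite size show that a limit of almost
minimizers satisfies a Bochner inequality
(Sections~\ref{sec:min} and~\ref{sec:limit}).

That inequality is local, so it lifts to the universal cover. There we show
that the heat kernel at time one varies slowly and is concentrated on a set
of bounded measure, except where the weighted scalar curvature is large
(Section~\ref{sec:heat}). This gives an equivariant map from $\tM$ to a
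Hilbert sphere. The region of large curvature may have enormous volume.
Proposition~\ref{prop:trace} removes its contribution to the Jacobian, by
minimizing the trace norm of the differential. The metric $\bar g$ is pulled
back by the resulting map.

Weighted scalar curvature is due to Perelman \cite{Per}, and our variational
problem is a form of the expander entropy of \cite{FIN}. The deformation in
Lemma~\ref{lem:deform}(ii) is a bounded variant of the graph deformation of
Schoen and Yau \cite{SY}. The idea of using such graphs with a fixed measure
and a logarithmic volume term comes from \cite{OAI1,OAI2}. In \cite{OAI2}
they produce a measured family of metrics on $\tM$. For a gap theorem we need
a single metric on $M$, and all our deformations take place on $M$ itself.

\section{Almost minimizing weighted metrics}\label{sec:min}

\subsection{Two deformations}

A \emph{weighted metric} is a pair $(g,m)$, where $m=e^\ell\,d\vol_g$ and
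$\ell$ is smooth. Unless stated otherwise, $\dv$, $\Delta=\dv\nabla$,
integrals and norms refer to $m$. Put $\Ric_m:=\Ric_g-\nabla^2\ell$ and
\[
  \Sc_{g,m}:=\Sc_g-2\tr\nabla^2\ell-|\nabla\ell|^2,
  \qquad
  \Wcal(g,m):=\Sc_{g,m}+2\ell .
\]
For a positive function $\varphi$,
\begin{equation}\label{eq:weight}
  \Sc_{g,\varphi^2m}=\Sc_{g,m}-4\varphi^{-1}\Delta\varphi .
\end{equation}

\begin{lemma}\label{lem:deform}
Let $(g,m)$ be a weighted metric.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $g'=e^{2\alpha}g$ and $m'=e^\alpha m$, then $\ell'=\ell-(n-1)\alpha$
and
\[
  \Sc_{g',m'}=e^{-2\alpha}\bigl(\Sc_{g,m}
  +2\ip{\nabla\ell}{\nabla\alpha}-(n-1)|\nabla\alpha|^2\bigr).
\]
\item For $u$ smooth and $s>0$, put $W=(1+s|\nabla u|^2)^{1/2}$,
$Y=\nabla u/W$ and $h=\dv Y$. Define $g'$ by
$g'^{-1}=g^{-1}-\frac s2Y\otimes Y$. Then $g\leq g'\leq2g$ and
\[
  \Sc_{g',m}-\Sc_{g,m}\geq
  \frac s2\bigl(W^{-6}|\nabla^2u|^2+2\dv(hY)-h^2\bigr).
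\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from the conformal laws for $\Sc$ and the Laplacian. In
(ii), both sides vanish in the interior of $\{du=0\}$, so by continuity we
may assume $du\neq0$. Let $\nu$, $A$ and $N=|\nabla u|^{-1}$ be the unit
normal, second fundamental form and lapse of the level sets $\Sigma$. The
Gauss and Riccati equations give
\[
  \Sc_{g,m}=\Sc_\Sigma-|A|^2-|\nabla^\Sigma\log N|^2
  -(\dv\nu)^2-2\nu(\dv\nu),
\]
where $\Sc_\Sigma$ is the weighted scalar curvature of $\Sigma$ for the
measure $m/du$.

Write $Z=\sqrt{s/2}\,Y=x\nu$ and $y=\sqrt{1-x^2}$, so that $x^2\leq1/2$.
Passing to $g'$ leaves $\Sc_\Sigma$ unchanged and replaces $(\nu,A,N)$ by
$(y\nu,yA,N/y)$. Using $x^2+y^2=1$, we find
\[
  \Sc_{g',m}-\Sc_{g,m}
  =(\dv Z)^2+2Z(\dv Z)+x^2|A|^2+\frac{(\nu x)^2}{y^2}
  +(2\beta-\beta^2)|\nabla^\Sigma\log N|^2,
\]
where $\beta=x^2/(Wy)^2$. Since $\beta\leq2x^2$, we have
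$2\beta-\beta^2\geq2x^2W^{-2}$. The claim now follows from
$\nu x=\sqrt{s/2}\,W^{-3}\nabla^2u(\nu,\nu)$ and
\[
  |\nabla^2u|^2=|\nabla u|^2\bigl(|A|^2+2|\nabla^\Sigma\log N|^2\bigr)
  +\nabla^2u(\nu,\nu)^2. \qedhere
\]
\end{proof}

\subsection{Choice of a sequence}

From now on, $g_0$ denotes the given metric, with $\Sc_{g_0}\geq-1$. The
following selection is modeled on the Borwein--Preiss principle \cite{BP}.

\begin{proposition}\label{prop:sequence}
There are weighted metrics $(g_j,m_j)$, $j\geq1$, with
$g_0\leq g_1\leq\cdots$ and the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The masses $m_j(M)$ are nonincreasing and at most $2\vol_{g_0}(M)$.
Moreover, $0\leq\Wcal(g_j,m_j)\leq1$ and $\kappa_j:=2n+1-\ell_j\geq0$.
\item If $1\leq k<j$, then
$m_j\{d\vol_{g_j}\geq e\,d\vol_{g_k}\}\leq2^{4-k}$.
\item Let $(g',m')$ be a weighted metric with $g'\geq g_j$, and let $w$ be a
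continuous function such that
\[
  w\leq\Wcal(g',m')-\Wcal(g_j,m_j)-\log(d\vol_{g'}/d\vol_{g_j}).
\]
Then there is a smooth $\varphi>0$ such that
\[
  \int\bigl(4|\nabla\varphi|_{g'}^2+2(\varphi-1)^2+w\varphi^2\bigr)\,dm'
  \leq2\bigl(m'(M)-m_j(M)+4^{-j}\bigr).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $(g,m)$ be a weighted metric, $b$ a smooth function, and
$w\leq\Wcal(g,m)-b$. By \eqref{eq:weight}, the equation
$\Wcal(g,\varphi^2m)=b$ reads
\[
  -4\Delta\varphi+(\Wcal(g,m)-b)\varphi+4\varphi\log\varphi=0 .
\]
Small and large positive constants are sub- and supersolutions, so there is a
smooth solution $\varphi>0$. If $w\geq0$, then $\varphi\leq1$ by the maximum
principle. Multiplying by $\varphi$, and then using
$t\log t+wt/2\geq t-e^{-w/2}$, gives
\begin{equation}\label{eq:relax}
  \int\bigl(4|\nabla\varphi|^2+w\varphi^2+2\varphi^2\log\varphi^2\bigr)\leq0,
  \qquad
  \int\varphi^2\leq\int e^{-w/2}.
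\end{equation}
Starting from $e^{1/2}d\vol_{g_0}$, we obtain $m_0$ with $\Wcal(g_0,m_0)=0$
and $m_0(M)\leq2\vol_{g_0}(M)$.

Suppose that $(g_k,m_k)$ has been chosen for $k<j$. For $g\geq g_{j-1}$, put
\[
  b_j(g):=\sum_{k=0}^{j-1}2^{-k-1}
  \beta\Bigl(\log\frac{d\vol_g}{d\vol_{g_k}}\Bigr),
  \qquad\beta(t):=\frac t{1+t}.
\]
Then $0\leq b_j\leq1$, and $b_j(g')-b_j(g)\leq\log(d\vol_{g'}/d\vol_g)$ for
$g'\geq g$. Let $\mathcal C_j$ be the set of pairs $(g,m)$ with
$g\geq g_{j-1}$ and $\Wcal(g,m)=b_j(g)$. It contains $(g_{j-1},m_{j-1})$.
Choose $(g,m)\in\mathcal C_j$ whose mass is at most $m_{j-1}(M)$ and within
$4^{-j}$ of the infimum.

We now arrange that $\ell\leq2n+1$. For $\alpha\geq0$, the pair $(g',m')$ of
Lemma~\ref{lem:deform}(i) satisfies
\begin{multline}\label{eq:conformal}
  \Wcal(g',m')-\Wcal(g,m)-\log(d\vol_{g'}/d\vol_g)\\
  \geq(1-e^{-2\alpha})(2\ell-1)-(3n-2)\alpha
  +e^{-2\alpha}\bigl(2\ip{\nabla\ell}{\nabla\alpha}
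  -(n-1)|\nabla\alpha|^2\bigr).
\end{multline}
Take $\alpha=\alpha(\ell)$ with $0\leq\alpha\leq1/2$ and
$0\leq(n-1)\alpha'\leq1$, vanishing exactly for $\ell\leq2n$. The right-hand
side is then at least $2\alpha$. By \eqref{eq:relax}, we get a pair in
$\mathcal C_j$ of no larger mass whose logarithmic density is at most
$\ell-(n-1)\alpha(\ell)$. After finitely many repetitions $\ell\leq2n+1$.
Call the result $(g_j,m_j)$. This gives (i).

Part (iii) follows from \eqref{eq:relax} with $b=b_j(g')$, the inequality
$\varphi^2\log\varphi^2\geq(\varphi-1)^2+\varphi^2-1$, and almost minimality.
For (ii), apply \eqref{eq:relax} to $(g_j,m_j)$ with $b=b_k(g_j)$ and
$w=2^{-k-1}\beta(\log(d\vol_{g_j}/d\vol_{g_k}))$. Almost minimality in
$\mathcal C_k$ gives
\[
  m_k(M)-4^{-k}\leq\int e^{-w/2}\,dm_j\leq m_k(M)-\frac14\int w\,dm_j .
\]
Since $\beta(1)=1/2$, part (ii) follows.
\end{proof}

\subsection{A Hessian estimate}

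Suppose that $|u|\leq1$, $|\dv Y|\leq2$ and $|Y|^2\leq\ip Y{\nabla u}$.
Integrating $\dv(u\xi^2Y)$ gives, for every Lipschitz function $\xi$,
\begin{equation}\label{eq:form}
  \int\xi^2|Y|^2\leq4\int\bigl(\xi^2+|\nabla\xi|^2\bigr).
\end{equation}
Objects with index $j$ are measured using $(g_j,m_j)$.

\begin{lemma}\label{lem:hessian}
Let $v_j$ be smooth functions with $|v_j|+|\Delta v_j|\leq1$. There are
Lipschitz vector fields $Z_j$, bounded in $L^4\cap W^{1,2}$, and symmetric
tensors $H_j$, such that $Z_j-\nabla v_j\to0$ in $L^2$, $\nabla Z_j-H_j\to0$
in measure, and
\[
  \int|H_j|^2\leq\int\bigl((\Delta v_j)^2+3|\nabla v_j|^2\bigr)+o(1).
\]
\end{lemma}

\begin{proof}
We omit the index and put $s=2^{-j}$ and $f=v-\Delta v$. In the notation of
Lemma~\ref{lem:deform}(ii), solve
\[
  h=\dv Y=u-f.
\]
The maximum principle gives $|u|\leq1$, hence $|h|\leq2$. At a maximum of
$|\nabla u|$, differentiating the equation gives
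$\ip{\nabla u}{\nabla h}\leq-\Ric_m(Y,\nabla u)$. Since $|Y|\leq s^{-1/2}$,
this bounds $|\nabla u|$ for fixed $j$. The continuity method therefore
yields a smooth solution.

Since $-\log(1-t)\leq2t$ on $[0,1/2]$, we may use
Proposition~\ref{prop:sequence}(iii) with $m'=m$ and
\[
  w=\frac s2\bigl(W^{-6}|\nabla^2u|^2+2\dv(hY)-h^2-3|Y|^2\bigr).
\]
After an integration by parts, it gives
\[
  2\|\varphi-1\|_{W^{1,2}}^2+\frac s2\int\varphi^2W^{-6}|\nabla^2u|^2
  \leq2s^2+\frac s2\int\bigl(\varphi^2(h^2+3|Y|^2)
  +4\varphi h\ip Y{\nabla\varphi}\bigr).
\]
Apply \eqref{eq:form} first to $\varphi$ and then to $\varphi-1$. For large
$j$, with $C$ independent of $j$, we obtain
\begin{equation}\label{eq:phi}
  \|\varphi-1\|_{W^{1,2}}^2\leq Cs,
  \qquad
  \int\varphi^2W^{-6}|\nabla^2u|^2\leq\int(h^2+3|Y|^2)+o(1)\leq C.
\end{equation}

Let $\theta$ be a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.
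Put
\[
  \zeta:=\min\{\varphi,1\}\,\theta(s|\nabla u|^2),\qquad
  Z:=\zeta\nabla u,\qquad H:=\zeta W^{-3}\nabla^2u .
\]
Since $\int|Y|^2\leq C$, both $W$ and $\zeta$ tend to $1$ in measure. By
\eqref{eq:phi}, $\int|\nabla\zeta|^2\leq Cs$. On the support of $\zeta$ we
have $s|\nabla u|^2\leq2$. Hence $|Z|\leq\sqrt3\,|Y|$, the field $Z$ is
bounded in $W^{1,2}$, and $\nabla Z-H\to0$ in measure. Taking $\xi=|Z|$ in
\eqref{eq:form} bounds $Z$ in $L^4$. Moreover,
\[
  \int(1-\zeta^2)|Y|^2\leq\int(1-\zeta^2)\ip Y{\nabla u}
  =\int u\bigl(2\zeta\ip Y{\nabla\zeta}-(1-\zeta^2)h\bigr)\longrightarrow0 .
\]
Thus $Y-Z\to0$ and $\nabla(\zeta u)-Y\to0$ in $L^2$. Finally, test
$u-\dv Y=v-\Delta v$ with $z=\zeta u-v$. This gives
\[
  \|z\|_{W^{1,2}}^2=\int(\zeta u-u)z+\int\ip{\nabla(\zeta u)-Y}{\nabla z},
\]
so $z\to0$ in $W^{1,2}$. Therefore $Y-\nabla v\to0$ and $h-\Delta v\to0$ in
$L^2$, and \eqref{eq:phi} gives the last assertion.
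\end{proof}

\section{The limit space and its Bochner inequality}\label{sec:limit}

In this section and the next, we assume that $\lim m_j(M)>0$.

\subsection{The Dirichlet form}

Fix a nonprincipal ultrafilter, and take all limits in $j$ along it. Let
$(X,m)$ be the ultraproduct of the spaces $(M,m_j)$, with its Loeb measure
(see \cite{Cut}). We use the following standard facts. A sequence of Borel
functions bounded in $L^1$ has a pointwise limit on $X$, finite almost
everywhere, and Fatou's lemma holds. If the sequence is uniformly integrable,
its integrals converge to the integral of the limit. Every bounded measurable
function on $X$ is almost everywhere a limit of smooth functions with the
same bounds. We choose Borel orthonormal frames for the $g_j$. Then vector
fields have limits with values in $\mathbb R^n$, and similarly for tensors.

Let $\Dcal_0$ be the set of limits of smooth functions $v_j$ with
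$|v_j|+|\Delta v_j|$ uniformly bounded. Let $\Dcal$ consist of the smooth
functions of finitely many elements of $\Dcal_0$, represented by the
corresponding sequences. For these sequences $|\nabla v_j|^2$ and
$\Delta v_j$ are uniformly integrable, by Lemma~\ref{lem:hessian}, and
\eqref{eq:form} gives
\begin{equation}\label{eq:form2}
  \int\xi^2|\nabla v_j|^2\leq C\|\xi\|^2_{W^{1,2}}.
\end{equation}
Put $\nabla v:=\lim\nabla v_j\in L^4$. This depends only on $v$, because
$v=0$ implies $\int|\nabla v|^2=-\lim\int v_j\Delta v_j=0$.

Let $\Fcal$ be the completed $\sigma$-algebra generated by $\Dcal$, and
$\mathbb E$ the conditional expectation onto it. Spaces of scalar functions
refer to $\Fcal$, but vector and tensor fields need not be
$\Fcal$-measurable. For $v\in\Dcal$, put
$\Delta v:=\mathbb E(\lim\Delta v_j)\in L^2$. Then
$\int\ip{\nabla v}{\nabla v'}=-\int v'\Delta v$, so the form
$\int|\nabla v|^2$ is closable. Let $V$ be the domain of its closure. The
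gradient extends to $V$ and obeys the chain rule, so we have a strongly local
Dirichlet form.

We write $\Delta$ for its generator, $P_t$ for its semigroup, and $\Tcal$ for
the bounded functions in the domain of $\Delta$. If $f=\lim f_j$ is bounded
and $\Fcal$-measurable, then
\[
  f^\tau:=(1-\tau\Delta)^{-1}f=\lim\,(1-\tau\Delta)^{-1}f_j\in\Dcal_0 .
\]
Let $\Pi$ be the orthogonal projection of $L^2(X;\mathbb R^n)$ onto the closed
span of the fields $c\nabla v$, where $c,v\in\Dcal$. It commutes with
multiplication by bounded $\Fcal$-measurable functions.

\begin{lemma}\label{lem:weak}
Let $w_j$ be Lipschitz functions, bounded in $L^\infty\cap W^{1,2}$. Then
$w=\lim w_j$ belongs to $V$, and $\nabla w=\Pi(\lim\nabla w_j)$.
\end{lemma}

\begin{proof}
We may assume that $w_j$ is smooth. The functions
$\lim(1-\tau\Delta)^{-1}w_j\in\Dcal_0$ have bounded energy and lie within
$C\sqrt\tau$ of $w$ in $L^2$. Hence $w\in V$. For $c,v\in\Dcal$,
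\[
  \int c\ip{\lim\nabla w_j}{\nabla v}=-\lim\int w_j\dv(c_j\nabla v_j)
  =\int c\ip{\nabla w}{\nabla v}.\qedhere
\]
\end{proof}

A \emph{lift} of $v\in\Dcal$ is a sequence of Lipschitz vector fields $Z_j$,
bounded in $L^4\cap W^{1,2}$, such that $\lim Z_j=\nabla v$ and
$H^v:=\lim\nabla Z_j$ is symmetric. Lemma~\ref{lem:hessian} provides lifts on
$\Dcal_0$. By \eqref{eq:form2}, the fields
$\sum_iF_i(v_j^1,\dots,v_j^k)Z^i_j$ lift $F(v^1,\dots,v^k)$, with
\begin{equation}\label{eq:chain}
  H^{F(v)}=\sum_iF_iH^{v^i}+\sum_{i,l}F_{il}\,\nabla v^i\otimes\nabla v^l .
\end{equation}

\begin{lemma}\label{lem:lift}
For $v\in\Dcal$, the function $q=|\nabla v|$ belongs to $V$, and
$\nabla q=\Pi(1_{\{q>0\}}H^v\nabla v/q)$. For $a,b,c,d\in\Dcal$ and any lifts
of $a$ and $b$,
\begin{equation}\label{eq:parts}
  \int c\bigl(H^a(\nabla b,\nabla d)+H^b(\nabla a,\nabla d)\bigr)
  =-\int\ip{\nabla a}{\nabla b}
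  \bigl(c\Delta d+\ip{\nabla c}{\nabla d}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:weak} to $F(|Z_j|^2)$, where $F$ is smooth and $F'$ has
compact support. We get $F(q^2)\in V$, with gradient
$\Pi(2F'(q^2)H^v\nabla v)$. Letting $F(t^2)\to t$ with bounded derivatives
proves the first assertion. Letting $F(t)\to t$ proves \eqref{eq:parts} for
$a=b$. The general case follows by polarization, since a sum of lifts is a
lift.
\end{proof}

By density, $|\nabla w|$ is therefore $\Fcal$-measurable for every $w\in V$.
In particular, $\nabla w=\Pi Z$ implies $|\nabla w|^2\leq\mathbb E|Z|^2$.

\subsection{The limit of the weights}

Put $\kappa:=\lim\kappa_j\in[0,\infty]$ and
$\kappa\wedge N:=\min\{\kappa,N\}$.

\begin{lemma}\label{lem:kappa}
For every $N>0$ we have $\kappa\wedge N\in V$, and
\begin{equation}\label{eq:super}
  -\int\ip{\nabla(\kappa\wedge N)}{\nabla f}\leq2\int(\kappa\wedge N)f
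  \qquad\text{for all }f\in V,\ f\geq0.
\end{equation}
Define $\Delta_0v:=\Delta v+\ip{\nabla\kappa}{\nabla v}$ on
$\{\kappa<\infty\}$, and $\Delta_0v:=0$ elsewhere. Then every lift of
$v\in\Dcal$ satisfies $\mathbb E\tr H^v=\Delta_0v$ on $\{\kappa<\infty\}$.
\end{lemma}

\begin{proof}
Let $\eta$ be a smooth nonincreasing function on $[0,\infty)$, positive
exactly on $[0,N)$ and zero elsewhere, with $\eta^2\leq C|\eta'|$. Put
$\Lambda(t)=\int_0^t\eta$. Let $f=\lim f_j\in\Dcal$, with $f_j$ bounded below
by a positive constant. Take $s=2^{-j}$ and $\alpha=s\eta(\kappa_j)f_j$, and
let $w$ be the right-hand side of \eqref{eq:conformal}. Omitting indices, for
large $j$ we have
\[
  e^\alpha w\geq s\bigl((2-4\kappa)\eta f+|\eta'|f|\nabla\kappa|^2
  -2e^{-\alpha}\eta\ip{\nabla\kappa}{\nabla f}\bigr)-Cs^2(1+|\nabla f|^2).
\]
Also $m'(M)-m_j(M)=s\int\eta f+O(s^2)$, and
\[
  2\eta|\nabla\kappa||\nabla f|
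  \leq\tfrac12|\eta'|f|\nabla\kappa|^2+C|\nabla f|^2 .
\]
Proposition~\ref{prop:sequence}(iii) and \eqref{eq:form2} first give
\[
  \|\varphi-1\|^2_{W^{1,2}}\leq Cs,\qquad
  \int\varphi^2|\eta'||\nabla\kappa|^2\leq C,
\]
and then
\begin{equation}\label{eq:preSuper}
  -\int\varphi^2\eta\ip{\nabla\kappa}{\nabla f}\leq2\int\kappa\eta f+o(1).
\end{equation}

Put $\hat\varphi=\min\{\varphi,1\}$. Lemma~\ref{lem:weak} applies to
$\hat\varphi\Lambda(\kappa_j)$, so $\Lambda(\kappa)\in V$. Since $N$ is
arbitrary, all truncations of $\kappa$ belong to $V$. By \eqref{eq:form2},
$(\varphi-1)\nabla f_j\to0$ in $L^2$, so the integrand in
\eqref{eq:preSuper} is uniformly integrable. Hence
\[
  -\int\ip{\nabla\Lambda(\kappa)}{\nabla f}\leq2\int\kappa\,\eta(\kappa)f .
\]
Let $\eta\to1_{[0,N)}$ boundedly. Approximating a general $f\geq0$ gives
\eqref{eq:super}.

For $c\in\Dcal$ and a lift $Z_j$, the divergence theorem gives
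\[
  \int c_j\hat\varphi\,\eta(\kappa_j)\tr\nabla Z_j
  =-\int\bigl\langle Z_j,\nabla(c_j\hat\varphi\,\eta(\kappa_j))
  -c_j\hat\varphi\nabla\Lambda(\kappa_j)\bigr\rangle .
\]
By Lemma~\ref{lem:weak}, the limit of this identity is
$\int c\,\eta(\kappa)\tr H^v=\int c\,\eta(\kappa)\Delta_0v$.
\end{proof}

\subsection{The Bochner inequality}

Lemma~\ref{lem:hessian} is an integrated inequality. We localize it with
oscillating test functions, as in Nash's twist \cite{Nash}.

\begin{proposition}\label{prop:bochner}
Let $v\in\Tcal$ and $q=|\nabla v|$. Then $q\in V\cap L^4$, and every
nonnegative $\psi\in\Tcal+\mathbb R$ satisfies
\begin{multline}\label{eq:bochner}
  \int\Bigl(\psi\max\bigl\{|\nabla q|^2,\tfrac1n(\Delta_0v)^2\bigr\}
  +q\ip{\nabla q}{\nabla\psi}\Bigr)\\
  \leq\int\Bigl(\psi\bigl((\Delta v)^2+3q^2\bigr)
  +\Delta v\,\ip{\nabla v}{\nabla\psi}\Bigr).
\end{multline}
\end{proposition}

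\begin{proof}
Suppose that $q\in V$, and let $\xi\in V$ be bounded with bounded gradient.
Testing $\Delta v$ against $v\xi^2(q\wedge N)^2$ and letting $N\to\infty$
gives
\begin{equation}\label{eq:L4}
  \int\xi^2q^4\leq C\|v\|_\infty^2
  \int\bigl(\xi^2|\nabla q|^2+q^2|\nabla\xi|^2+\xi^2(\Delta v)^2\bigr).
\end{equation}

Consider the closed span in $L^2$ of the tensors
$c(\nabla a\otimes\nabla b+\nabla b\otimes\nabla a)$ and
$c\,1_{\{\kappa<N\}}\mathrm{Id}$, where $a,b,c\in\Dcal$ and $N>0$. For
$v\in\Dcal$, let $\Hess v$ be the projection of $H^v$ onto this space. By
\eqref{eq:parts} and Lemma~\ref{lem:kappa}, it does not depend on the lift.
The projection commutes with multiplication by bounded $\Fcal$-measurable
functions. Hence \eqref{eq:chain} and Lemmas~\ref{lem:lift}
and~\ref{lem:kappa} remain true for $\Hess$. In particular,
\begin{equation}\label{eq:kato}
  \max\bigl\{|\nabla q|^2,\tfrac1n(\Delta_0v)^2\bigr\}
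  \leq\mathbb E|\Hess v|^2 .
\end{equation}

We claim that every $v\in\Dcal$ satisfies
\begin{equation}\label{eq:global}
  \int|\Hess v|^2\leq\int\bigl((\Delta v)^2+3|\nabla v|^2\bigr).
\end{equation}
If $v\in\Dcal_0$, represent it by $(1-\Delta)^{-1}f_j$, where
$\lim f_j=v-\Delta v$, and use Lemma~\ref{lem:hessian}. In general,
$v^\tau\to v$ in the graph norm of $\Delta$, and $\nabla v^\tau$ is bounded
in $L^4$ by \eqref{eq:L4}. So $\Hess v^\tau\to\Hess v$ weakly, by
\eqref{eq:parts} and Lemma~\ref{lem:kappa}. This proves \eqref{eq:global}.

Let $\chi,v\in\Dcal$. Add the inequalities \eqref{eq:global} for
$\chi\cos Lv$ and $\chi\sin Lv$. The terms of order $L^4$ cancel, and there
are no terms of odd order. Dividing by $L^2$ and letting $L\to\infty$ gives
\begin{multline*}
  0\leq\int\Bigl(2\chi\Hess\chi(\nabla v,\nabla v)-2q^2\chi\Delta\chi
  +\bigl(\chi\Delta v+2\ip{\nabla\chi}{\nabla v}\bigr)^2\\
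  -|\chi\Hess v+\nabla\chi\otimes\nabla v+\nabla v\otimes\nabla\chi|^2
  +3\chi^2q^2\Bigr).
\end{multline*}
Apply \eqref{eq:parts} with $(a,b,c,d)=(\chi,v,\chi,v)$ and with
$(v,v,\chi,\chi)$. For $\psi=\chi^2$, the inequality becomes
\[
  \int\bigl(\psi|\Hess v|^2+\Hess v(\nabla v,\nabla\psi)\bigr)
  \leq\int\bigl(\psi((\Delta v)^2+3q^2)
  +\Delta v\ip{\nabla v}{\nabla\psi}\bigr).
\]
With \eqref{eq:kato}, this proves \eqref{eq:bochner} for $v,\psi\in\Dcal$
with $\inf\psi>0$, and hence for $\psi\geq0$ in $\Dcal$.

Now let $v\in\Tcal$ and $q_\tau=|\nabla v^\tau|$. By the case $\psi=1$ and
\eqref{eq:L4}, the $q_\tau$ are bounded in $V\cap L^4$. Thus
$\nabla q_\tau\to\nabla q$ weakly and $q_\tau\nabla\psi\to q\nabla\psi$
strongly in $L^2$. Inequality \eqref{eq:bochner} passes to the limit by lower
semicontinuity. Finally, for $\psi\in\Tcal$ we use that
$\nabla\psi^\tau\to\nabla\psi$ weakly in $L^4$.
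\end{proof}

The next lemma is the usual Bakry--\'Emery interpolation (see
\cite[Section~4.7]{BGL}).

\begin{lemma}\label{lem:semigroup}
There is an absolute constant $C$ such that, for $f\in L^2\cap L^\infty$,
\[
  |\nabla P_1f|^2\leq C\bigl(P_1f^2-(P_1f)^2\bigr).
\]
If also $f\in V$, then $P_1f^2-(P_1f)^2\leq CP_1|\nabla f|^2$ and
$|\nabla P_Tf|^2\leq e^{6T}P_T|\nabla f|^2$.
\end{lemma}

\begin{proof}
Let $\psi\geq0$ belong to $L^2\cap L^\infty$. For $0<t<T$, put
$v=P_{T-t}f$ and $G(t)=\int|\nabla v|^2P_t\psi$. Then
\[
  G'=2\int\bigl((\Delta v)^2P_t\psi+\Delta v\ip{\nabla v}{\nabla P_t\psi}
  -q\ip{\nabla q}{\nabla P_t\psi}\bigr)\geq-6G
\]
by \eqref{eq:bochner}, while $\frac d{dt}\int v^2P_t\psi=2G$. Integrating in
$t$ gives all three inequalities, since $\psi$ is arbitrary.
\end{proof}

\section{Heat flow on the universal cover}\label{sec:heat}

\subsection{Lifting the inequality}

Let $\pi:X\to M$ send a sequence of points to its limit. Since $g_j\geq g_k$
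for $j\geq k$, a function $\xi$ that is $1$-Lipschitz for some $g_k$ defines
an element of $V$ with $|\nabla\xi|\leq1$. Put $\tX:=X\times_M\tM$, with the
lifted measure $m$. Partitions of unity on $M$ and locality of the gradient
lift the Dirichlet form to $\tX$. We keep the notation $V$, $\Delta$, $P_t$
and $\Tcal$. A subset of $\tX$ is \emph{bounded} if its image in $\tM$ is.

\begin{lemma}\label{lem:cover}
Proposition~\ref{prop:bochner} and Lemma~\ref{lem:semigroup} hold on $\tX$.
\end{lemma}

\begin{proof}
On $X$, inequality \eqref{eq:bochner} extends to all bounded $\psi\geq0$ in
$V$ with $\nabla\psi\in L^4$. Indeed, $\nabla P_t\psi$ is bounded in $L^4$ as
$t\to0$, by Lemma~\ref{lem:semigroup}.

Let $v\in\Tcal$ on $\tX$. Choose smooth cutoffs $\xi,\xi_1$ supported in one
sheet over a small ball of $M$, with $\xi_1=1$ near the support of $\xi$.
Regard $u=\xi_1v$ as a function on $X$, and put
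$z=u^\tau-u=\tau\Delta u^\tau$. The spectral theorem gives
$\|z\|_2^2=o(\tau)$. Near the support of $\xi$ we have
$z-\tau\Delta z=\tau\Delta v$. Testing with $\xi^2z$ gives
\[
  \|\xi z\|_2^2\leq\tau\|z\nabla\xi\|_2^2+\tau\|\xi z\|_2\|\xi\Delta v\|_2 .
\]
Hence $\limsup\|\xi\Delta u^\tau\|_2\leq\|\xi\Delta v\|_2$. Since
$u^\tau\to u$ in $V$, it follows that $\xi\Delta u^\tau\to\xi\Delta v$ weakly,
and then strongly, in $L^2$.

By \eqref{eq:bochner} with $\psi=\xi^2$ and \eqref{eq:L4}, the functions
$\xi|\nabla u^\tau|$ are bounded in $V\cap L^4$. Passing to the limit as
before proves \eqref{eq:bochner} for $v$, whenever $\psi$ is supported in the
interior of $\{\xi=1\}$. The inequality is linear in $\psi$, so it holds for
all weights of bounded support. Cutoffs of bounded gradient exhausting $\tM$
now give $q\in V\cap L^4$, and then \eqref{eq:bochner} in general. The proof
of Lemma~\ref{lem:semigroup} applies unchanged.
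\end{proof}

Let $d$ be the $g_0$-distance from a point of $\tM$, and let $f$ be bounded
with bounded support. The standard energy estimate with an exponential weight
shows that $e^{Ad}P_tf$ and $e^{Ad}\nabla P_tf$ belong to
$L^2([0,1]\times\tX)$ for every $A$. The measure of $\{d\leq R\}$ grows at
most exponentially. So we may test the heat equation against periodic
functions and Lipschitz functions of linear growth. In particular,
$\int P_tf=\int f$.

\subsection{Concentration of the heat kernel}

The following proposition replaces Bishop's inequality. Its proof adapts Ni's
entropy formula \cite{Ni}.

\begin{proposition}\label{prop:heat}
For every $L\geq0$ there is a constant $C=C(n,L)$ with the following
properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $d:\tM\to\mathbb R$ is $1$-Lipschitz for some $g_k$, then
$|P_td-d|\leq C\sqrt t$ almost everywhere on $\{\kappa\leq L\}$, for
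$0<t\leq1$.
\item If $E\subset\{\kappa\leq L\}$ has positive measure, then there is
$B\subset\tX$ with $m(B)\leq C$ such that $P_11_B\geq11/12$ on a subset of
$E$ of positive measure.
\end{enumerate}
\end{proposition}

\begin{proof}
\step{Step 1: Fisher information.}
Let $f$ be a bounded probability density with bounded support, vanishing
outside $\{\kappa\leq L\}$. For $0<t\leq1$ and $\delta>0$, put
\[
  v=P_tf,\qquad u=v+\delta,\qquad w=\log(u/\delta)\in\Tcal,
\]
\[
  I=\int u|\nabla w|^2,\qquad K_N=\int(\kappa\wedge N)v .
\]
By \eqref{eq:super}, $K_N'\leq2K_N$. Hence $K:=\int\kappa v\leq e^2L$, and
$v$ vanishes on $\{\kappa=\infty\}$. Write $q=|\nabla w|$. Differentiating
$I$ and applying \eqref{eq:bochner} to $w$, with $\psi=u$, gives
\[
  I'=2\int\bigl(q\ip{\nabla q}{\nabla u}-u(\Delta w)^2
  -\Delta w\ip{\nabla w}{\nabla u}\bigr)
  \leq6I-\frac2n\int u(\Delta_0w)^2 .
\]
The last integral is at least $y^2$, where
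$y:=-\int_{\{\kappa<N\}}v\Delta_0w$. We have
$v\nabla w=\nabla v-\delta\nabla w$ and $0\leq\delta w\leq v$. Applying
\eqref{eq:super} to $\delta w$, we get
\[
  y\geq I+K_N'-2K_N+r_N,\qquad r_N:=\int_{\{\kappa\geq N\}}v\Delta w .
\]
Since $\frac2nt^2y^2\geq2ty-\frac n2$, it follows that
\[
  (t^2I)'\leq6t^2I+\frac n2-2tK_N'+4tK_N-2tr_N .
\]

For fixed $f$ and $\delta$, both $tI$ and $t\|\Delta w\|_2$ are bounded, by
the spectral theorem and \eqref{eq:L4}. So we may integrate from $0$ and let
$N\to\infty$:
\[
  t^2I(t)\leq\frac{nt}2-2tK(t)
  +\int_0^t\bigl(2K(s)+4sK(s)+6s^2I(s)\bigr)\,ds .
\]
Gronwall's inequality gives $I\leq C/t$. Substituting this back gives
$I\leq\frac n{2t}-2\bar K'+C$, where $\bar K(t)=t^{-1}\int_0^tK$ takes values
in $[0,e^2L]$. Thus, uniformly in $f$, $\delta$ and $r\in(0,1)$,
\begin{equation}\label{eq:fisher}
  I(t)\leq\frac Ct,\qquad\int_{r^2}^1I\,dt\leq-n\log r+C .
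\end{equation}
Letting $\delta\to0$ gives $\int|\nabla v|\leq C/\sqrt t$. Therefore
$|\int f(P_td-d)|\leq C\sqrt t$ for every $f$, which proves (i).

\step{Step 2: The initial scale.}
By Proposition~\ref{prop:sequence}(i) and (ii), the measure
$\bar m:=\pi_*m=\lim m_j$ is at most $e^{2n+2}d\vol_{g_k}$ plus a measure of
mass at most $2^{4-k}$. This holds for every $k$. Hence $\bar m$ is
absolutely continuous, and $\bar m$-almost every point is, for some $k$, a
Lebesgue point of $d\bar m/d\vol_{g_k}$ with value at most $2e^{2n+2}$.

Choose a lift $x\in\tM$ of such a point in the support of the push-forward of
$m|_E$. Let $d$ be the $g_k$-distance from $x$. For all sufficiently small
$r$,
\[
  \int_{\tX}e^{-d/r}\leq C(n)r^n .
\]
Let $f$ be the normalized indicator function of $E\cap\{d<r\}$. At time
$r^2$, Jensen's inequality and (i) give
\[
  -\int v\log v\leq\log\int e^{-d/r}+\frac1r\int v\,d\leq n\log r+C .
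\]

\step{Step 3: Time one.}
The quantity $S=\int(uw-v)$ satisfies $S'=-I$ and
\[
  \int v\log(v/\delta)-1\leq S\leq\int vw .
\]
By Step~2 and \eqref{eq:fisher}, the terms $n\log r$ cancel, and at time one
\[
  \int fP_1w=\int vw\geq\log(1/\delta)-C .
\]
For this $w$, put $\Sigma=P_1w^2-(P_1w)^2$. Lemma~\ref{lem:semigroup} gives
$\int f\Sigma\leq CI(1)\leq C$. Choose $\delta=\delta(n,L)$ so small that
$\int f(P_1w-\Sigma)>4$. Then $P_1w\geq\Sigma+4$ on a subset of $E$ of
positive measure. On this subset, Chebyshev's inequality gives
\[
  P_11_{\{w\leq1\}}\leq\frac\Sigma{(\Sigma+3)^2}\leq\frac1{12}.
\]
The set $B=\{w>1\}\subset\{v>\delta\}$ has measure at most $1/\delta$.
\end{proof}

\section{The trace norm and regions of positive curvature}\label{sec:trace}

This section concerns a single smooth weighted metric. Let
$\mathcal H=\ell^2(\Gamma\times\{0,\dots,p\})$, with $\Gamma$ acting by left
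translation. All maps $\tM\to\mathcal H$ are equivariant, so they are
sections of a flat Hilbert bundle over $M$. We write
$\lambda_1,\dots,\lambda_n$ for the singular values of $du$, and
$\Jac u=\prod_i\lambda_i$. Where $\Jac u>0$, we have the polar decomposition
$du=US$, with $U$ an isometric embedding and $S$ symmetric and positive.

\subsection{The polar frame}

Our use of the frame $U$ recalls Nester's special orthonormal frames
\cite{Nes}. The sign that we need comes from the symmetry of $\nabla du$.

\begin{lemma}\label{lem:polar}
Where $\Jac u>0$, we have $Q:=\sum_{i,k}\ip{\nabla_iU_k}{\nabla_kU_i}\geq0$.
\end{lemma}

\begin{proof}
Diagonalize $S$ at the point. The component of $\nabla_iU_k$ normal to the
image of $U$ is $(\nabla du)_{ik}^\perp/\lambda_k$. So the normal components
contribute a nonnegative amount to $Q$.

Put $A_{ikl}=\ip{\nabla_iU_k}{U_l}=-A_{ilk}$. The tangential contribution is
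$\sum A_{ikl}A_{kil}$, and its terms with a repeated index are squares or
zero. A triple of distinct indices, say $\{1,2,3\}$, contributes
$-2(xy+yz+zx)$, where $x=A_{123}$, $y=A_{231}$ and $z=A_{312}$. The
expression
\[
  \ip{(\nabla du)_{ik}}{U_l}=\lambda_kA_{ikl}+\nabla_iS_{kl}
\]
is symmetric in $i,k$, and its last term is symmetric in $k,l$. Alternating
in all three indices gives
\[
  \lambda_1(y+z)+\lambda_2(z+x)+\lambda_3(x+y)=0 .
\]
Suppose that $xy+yz+zx>0$. Then $(y+z)(z+x)=z^2+xy+yz+zx>0$, and similarly
for the other pairs. So the three brackets are nonzero and have the same
sign, which is impossible.
\end{proof}

For $\mathcal H$-valued one-forms $\alpha,\beta$ of class $W^{1,2}$,
commuting derivatives and approximating by smooth forms gives
\begin{equation}\label{eq:commute}
  \int\Bigl(\sum_{i,k}\ip{\nabla_i\alpha_k}{\nabla_k\beta_i}
  -\ip{\dv\alpha}{\dv\beta}+\Ric_m(\alpha,\beta)\Bigr)=0 .
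\end{equation}

\subsection{A bound for the Jacobian}

Fix a smooth map $\Theta:\tM\to\mathcal H$ whose coordinates are compactly
supported and take values in $[0,1]$. Fix a smooth function
$\chi:[0,\infty)\to[0,1]$, equal to $0$ on $[0,1/100]$ and to $1$ on
$[1/50,\infty)$. We write $a^-=\max\{-a,0\}$.

\begin{proposition}\label{prop:trace}
There are constants $C_0=C_0(n)$ and $A_0=A_0(g_0,\Theta)$ with the following
property. Let $A\geq A_0$, and let $(g,m)$ be a weighted metric with
$g\geq g_0$. Let $\Psi:\tM\to\mathcal H$ be smooth, with nonnegative
coordinates and $|\Psi|=1$. Suppose that each coordinate of $\Theta$ equals
$1$ wherever that of $\Psi$ is nonzero. Put
\begin{align*}
  G(x,y)&:=A\chi(|y-\Psi(x)|)-C_0\min\{1+|d\Psi|^4,A^2|d\Psi|\},\\
  \Jcal(x,y)&:=\bigl((\Sc_{g,m}(x)+G(x,y))^-\bigr)^n .
\end{align*}
Then there are Lipschitz maps $u:\tM\to\mathcal H$ satisfying
$\ip u\Theta-|u|^2/8\geq1/4$ for which
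\[
  \int_M\bigl(\Jac u-\Jcal(x,u)\bigr)_+\,d\vol_g
\]
is arbitrarily small.
\end{proposition}

\begin{proof}
Fix $\eta>0$. We construct maps depending on a parameter $\eps\to0$.

\step{Step 1: A convex functional.}
Let $P_{\mathrm s}=\int_0^{|u-\Psi|}a(r)\,dr$. Here
$a(r)=r/(1-(100r)^2)^2$ until it reaches the value $A$, and it is continued
smoothly as a convex function whose slope at most doubles. Then $a\geq A$ for
$r\geq1/100$. The Hessian of $P_{\mathrm s}$ in $u$ lies between $1$ and an
absolute multiple of $\min\{A^{3/2},1+a^{3/2}\}$.

Put $t=\ip u\Theta-|u|^2/8$ and $P_{\mathrm b}=b(t)$. Here $b$ vanishes for
$t\geq1/2$, and $b'=-(1/2-t)^2/(t-1/4)^2$ on $[1/4+\eps,1/2]$. Continue $b$
as a convex $C^2$ function, affine for $t\leq1/4$, with
$b''\leq C(1+|b'|^{3/2})$ for an absolute constant $C$. Then
$b(1/4)\to\infty$ as $\eps\to0$.

The potential $P=P_{\mathrm s}+P_{\mathrm b}$ is uniformly convex in $u$. Its
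gradient $h=h_{\mathrm s}+h_{\mathrm b}$ is Lipschitz in $u$. Since
$t(\Psi)\geq7/8$ and $|\nabla_ut|^2=|\Theta|^2-t/2$, we have
\begin{equation}\label{eq:barrier}
  \ip{h_{\mathrm b}}{u-\Psi}\geq\tfrac18|b'|\bigl(3+|u-\Psi|^2\bigr),
  \qquad|h_{\mathrm b}|^2\geq\tfrac34|b'|^2 .
\end{equation}

Choose a smooth even convex function $\theta$ with $\theta(0)=0$ and
$\theta'(\lambda)=1-\eps/\lambda$ for $\lambda\geq2\eps$. Put
\[
  F(du):=\sum_i\theta(\lambda_i)+\tfrac12\eps^2|du|^2 .
\]
Then $|du|\leq2F+2n\eps$. At $du=US$ with $S$ diagonal, consider a direction
$T$, and write $T_{ik}=\ip{Te_k}{U_i}$ and $\theta'_i=\theta'(\lambda_i)$.
The second derivative of $\sum\theta(\lambda_i)$ in this direction is
\[
  \sum_{i,k}\Bigl(\frac{\theta_i'-\theta_k'}{\lambda_i-\lambda_k}
  \frac{(T_{ik}+T_{ki})^2}4
  +\frac{\theta_i'+\theta_k'}{\lambda_i+\lambda_k}
  \frac{(T_{ik}-T_{ki})^2}4\Bigr)
  +\sum_k\frac{\theta_k'}{\lambda_k}|(Te_k)^\perp|^2,
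\]
where a quotient is read as a derivative when $\lambda_i=\lambda_k$. So the
smooth function $F$ is uniformly convex with bounded Hessian. If all
$\lambda_i\geq2\eps$, then $DF=U-\eps US^{-1}+\eps^2du$ and
\begin{equation}\label{eq:convex}
  D^2F(T,T)\geq\eps\sum_{i,k}\frac{T_{ik}^2}{\lambda_i\lambda_k}
  +\eps\sum_k\frac{|(Te_k)^\perp|^2}{\lambda_k^2}.
\end{equation}

For a positive $C^1$ function $\rho$, the functional $\int\rho(F+P)$ has a
unique minimizer $u\in W^{1,2}$. By uniform convexity, $u$ depends
continuously on $\rho\in C^0$. Difference quotients give $u\in W^{2,2}$, and
\begin{equation}\label{eq:EL}
  \dv(\rho\,DF)=\rho h .
\end{equation}
Taking positive parts of the coordinates does not increase the functional, so
$u\geq0$. If $|u-\Psi|\leq1/50$, it follows that $\ip u\Theta\geq49/50$. At
such points $t>1/2$ and $h_{\mathrm b}=0$.

We claim that, where $\Jac u>0$,
\begin{equation}\label{eq:gain}
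  |h|^2+2\ip U{\nabla h}\geq2\sum_i\lambda_i+G(x,u).
\end{equation}
By \eqref{eq:barrier}, $\ip{h_{\mathrm s}}{h_{\mathrm b}}\geq0$. Convexity
and Young's inequality give
\[
  |h_{\mathrm s}|^2+2\ip U{\nabla h_{\mathrm s}}
  \geq\tfrac12a^2+2\sum_i\lambda_i-C_0\min\{1+|d\Psi|^4,A^2|d\Psi|\}.
\]
Where $b''\neq0$ we have $|u|\leq8|\Theta|$. Convexity therefore gives
\[
  |h_{\mathrm b}|^2+2\ip U{\nabla h_{\mathrm b}}
  \geq\tfrac34|b'|^2-C(g_0,\Theta)(b''+|b'|)
  \geq-C'(g_0,\Theta)\,\chi(|u-\Psi|).
\]
Since $a^2\geq A^2\chi$, inequality \eqref{eq:gain} holds when $A_0$ is large.

\step{Step 2: A superharmonic weight.}
From here on, $C$ may depend on all the data, but not on $\eps$ or on the
density $\nu$ below. Let
\[
  \mathcal K:=\Bigl\{\nu:\ 0\leq\nu\leq1/\eps,\ \int\nu=1\Bigr\},
  \qquad\rho:=(\eta-\Delta)^{-1}\nu .
\]
Then $\rho\in C^1$ and $\int\rho=1/\eta$. Positivity of the Green function
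gives $\rho\geq1/C$. Let $u=u_\nu$ be the corresponding minimizer. Compare
$u$ with $\Psi$, and test \eqref{eq:EL} with $u-\Psi$. By
\eqref{eq:barrier}, we get
\begin{equation}\label{eq:energy}
  \int\rho\bigl(F+P+|h_{\mathrm s}|+|b'|(1+|u|)\bigr)\leq C .
\end{equation}

Put $\mathcal B:=\sum_lD^2F(\nabla_ldu,\nabla_ldu)$. Taking $\alpha=du$ and
$\beta=\rho\,DF$ in \eqref{eq:commute} gives
\[
  \int\rho\mathcal B+\int\ip{\nabla\rho}{\nabla F}-\int\rho\ip{\Delta u}h
  \leq C\int\rho(1+F)\leq C .
\]
By the chain rule and convexity,
\[
  \Delta\bigl(P(x,u)\bigr)\geq\ip h{\Delta u}
  -C\bigl(|h_{\mathrm s}|+|b'|(1+|u|)\bigr).
\]
Here the term $2b'\ip{d\Theta}{du}$ is absorbed using $|b'||du|^2/4$.
Integrate by parts, and use $-\Delta\rho=\nu-\eta\rho$ and
\eqref{eq:energy}. We obtain a constant $\Lambda$, independent of $\eps$ and
$\nu$, such that
\begin{equation}\label{eq:selfbound}
  \int\rho\mathcal B+\int F(du_\nu)\,\nu\leq\Lambda .
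\end{equation}

We recall Ky Fan's inequality \cite{Fan}. Let $\Upsilon(\nu,\nu')$ be defined
on a compact convex set, lower semicontinuous in $\nu$ and concave in $\nu'$.
If $\Upsilon(\nu,\nu)\leq\Lambda$ for all $\nu$, then some $\nu$ satisfies
$\Upsilon(\nu,\nu')\leq\Lambda$ for all $\nu'$. We apply this to
$\int F(du_\nu)\nu'$ on $\mathcal K$ with the weak-$*$ topology, for which
$\nu\mapsto\rho\in C^0$ is continuous. Fix the resulting $\nu$.

The average of $F(du)$ over every set of measure at least $\eps$ is now at
most $\Lambda$. Hence $\{F>\Lambda\}$ has measure less than $\eps$, and the
integral of $F$ over it is at most $\Lambda\eps$. Consequently,
\begin{equation}\label{eq:almostLip}
  \int\bigl(|du|-2\Lambda-2n\bigr)_+\leq C\eps .
\end{equation}

\step{Step 3: The points of full rank.}
Put $J=\Jac u$ and $J_0=(\Jcal(x,u)^{1/n}+\eta)^n$, and let $w=\log(J/J_0)$.
Let $\xi=\xi_0(|du|/L)$, where $L\geq2$ and $\xi_0$ is a nonincreasing cutoff
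equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
\[
  \zeta:=w_+\xi\in W^{1,2}\cap L^\infty .
\]
Where $\zeta>0$, all $\lambda_i$ lie between $\eta^n(2L)^{1-n}$ and $2L$. We
take $\eps$ small compared with the first number. The pointwise formulas
below are used only on this set.

Write $z=\nabla\log\rho$ and $\rho^{-1}\dv(\rho U)=h+r$. Apply
\eqref{eq:commute} for the Riemannian measure to $\alpha=e^\ell\rho\zeta^2U$
and $\beta=U$. Here $U$ is multiplied by a cutoff in $du$ that equals $1$
near the above range of singular values. We have
$\sum_k\ip{U_k}{\nabla_kU_i}=-\sum_k\ip{\nabla_kU_k}{U_i}$, and the Ricci
term is $\Sc_g$. One more integration by parts gives
\[
  \int\rho\zeta^2(Q+\Sc_{g,\rho m})
  =\int\rho\bigl(\zeta^2|h+r|^2+2\ip{U\nabla\zeta^2}{h+r}\bigr).
\]
By \eqref{eq:weight} and $\Delta\rho\leq\eta\rho$, we have
$\Sc_{g,\rho m}\geq\Sc_{g,m}-2\eta+|z|^2$. Also
\[
  \int\rho\ip{U\nabla\zeta^2}h
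  =-\int\rho\zeta^2\bigl(\ip U{\nabla h}+\ip{h+r}h\bigr).
\]
Where $J>J_0$, we have $\sum\lambda_i\geq n((\Sc_{g,m}+G)^-+\eta)$.
Lemma~\ref{lem:polar} and \eqref{eq:gain} therefore yield
\begin{equation}\label{eq:local}
  \int\rho\zeta^2(\eta+|z|^2)
  \leq\int\rho\bigl(\zeta^2|r|^2+4\zeta\ip{\nabla\zeta}{U^*r}\bigr).
\end{equation}

By \eqref{eq:EL}, $r=\rho^{-1}\dv(\rho(\eps US^{-1}-\eps^2du))$.
Differentiating $du^*US^{-1}=\mathrm{Id}$ gives the Piola identity
\[
  U^*\sum_k\nabla_k(US^{-1})_k=-S^{-1}\nabla\log J .
\]
Since $|\nabla\log J_0|\leq C_L$, it follows that
\begin{align*}
  |r|&\leq C_L\eps\bigl(1+|z|+|\nabla du|\bigr),\\
  |U^*r+\eps S^{-1}\nabla w|&\leq C_L\eps\bigl(1+|z|+\eps|\nabla du|\bigr).
\end{align*}
The main term in \eqref{eq:local} is estimated by completing a square:
\[
  -4\eps\zeta\ip{\nabla\zeta}{S^{-1}\nabla w}
  \leq\eps w^3\ip{\nabla\xi}{S^{-1}\nabla\xi}.
\]
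Use \eqref{eq:convex} with $T=\nabla_ldu$, and keep only the terms $i=l$. By
the symmetry of $\nabla du$,
\[
  \eps\ip{\nabla\xi}{S^{-1}\nabla\xi}
  \leq\frac{C\eps}{L^2}\sum_{i,k}\frac{\ip{(\nabla du)_{ik}}{U_i}^2}{\lambda_k}
  \leq\frac CL\mathcal B .
\]
Moreover, $w\leq C\log L$, $|\nabla\zeta|\leq C_L(1+|\nabla du|)$ and
$\eps|\nabla du|^2\leq4L^2\mathcal B$. For small $\eps$, the remaining terms
on the right of \eqref{eq:local} are therefore at most
$\rho\zeta^2|z|^2+C_L\sqrt\eps\,\rho(1+\mathcal B)$. By
\eqref{eq:selfbound},
\[
  \int\zeta^2\leq\frac{C(\log L)^3}L+C_L\sqrt\eps ,
\]
with $C$ independent of $L$. Since $\zeta$ increases with $L$, it tends to
zero in $L^2$ for each fixed $L$. Together with \eqref{eq:almostLip}, this
shows that $(J-J_0)_+\to0$ in measure.

\step{Step 4: Lipschitz truncation.}
Remove the set where $t<1/4$, and the set where the local maximal function of
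$|du|$ exceeds $4\Lambda+4n$. Their measures tend to zero, by
\eqref{eq:energy} and \eqref{eq:almostLip}. On the remaining Lebesgue points,
$u$ is bounded and Lipschitz, uniformly in $\eps$ (compare
\cite[Section~6.6]{EG}). Extend it over finitely many evenly covered balls by
Kirszbraun's theorem, and glue with a partition of unity. Then project onto
$\{t\geq1/4\}$, which is a ball depending smoothly on $x$.

The resulting maps are uniformly Lipschitz and agree with $u$ outside a set
of measure $o(1)$. Hence they satisfy $\int(J-J_0)_+\to0$. Letting $\eta\to0$
completes the proof.
\end{proof}

\section{Volumes of balls and the gap theorem}

\subsection{Construction of the metric}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $g_0=g$, and suppose first that $\lim m_j(M)>0$.

\step{Step 1: A map on the limit space.}
Fix $o\in\tM$ and a bounded Borel fundamental domain containing $o$. Let
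$\Omega\subset\tX$ be its preimage. For an $\Fcal$-measurable partition
$\Omega=\Omega_1\sqcup\dots\sqcup\Omega_p$, put
$k_{\gamma,i}=P_11_{\gamma\Omega_i}$. These functions sum to $1$. By
Lemma~\ref{lem:semigroup}, almost everywhere
\[
  \Bigl|\sum c_{\gamma,i}\nabla k_{\gamma,i}\Bigr|^2
  \leq C\sum c_{\gamma,i}^2k_{\gamma,i}
\]
for all finitely supported families $c$. The gradients take values in
$\mathbb R^n$. Duality and taking a trace therefore give
$\sum|\nabla\sqrt{k_{\gamma,i}}|^2\leq Cn$.

Let $\chi_\gamma$ be the translates of a $g_0$-cutoff equal to $1$ on
$B(o,R)$, supported in $B(o,R+2)$, and with gradient at most $1$. Put
\[
  \Phi:=\bigl(\chi_\gamma\sqrt{k_{\gamma,i}}\bigr)_{\gamma,i}.
\]
Fix also a smooth map $\Phi^0:\tM\to\ell^2(\Gamma\times\{0\})$ of unit norm,
with nonnegative compactly supported coordinates. Let $\theta$ be a cutoff
equal to $1$ on $[0,1/2]$ and to $0$ on $[3/4,\infty)$. Put
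\begin{equation}\label{eq:Psi}
  \Psi:=\frac{(\Phi,\theta(|\Phi|^2)\Phi^0)}{|(\Phi,\theta(|\Phi|^2)\Phi^0)|}.
\end{equation}
The product rule gives constants $C_1=C_1(n)$ and $L_0\geq C_1$ such that
$|\nabla\Psi|\leq L_0-1$ almost everywhere, and $|\nabla\Psi|\leq C_1-1$
where $|\Phi|^2>3/4$. Neither constant depends on $R$ or on the partition.
Define $L=L(n)$ and $L_1\geq L$ by
\[
  2L=4n+3+C_0(1+C_1^4),\qquad2L_1=4n+3+C_0(1+L_0^4).
\]

By Proposition~\ref{prop:heat}(i), we can choose $R$ so that
$|\Phi|^2\geq0.99$ on $\{\kappa\leq L_1\}$, for every partition. We also
require the $\gamma$-coordinate of $\Phi^0$ to be supported in
$B(\gamma o,R)$. Let $D$ bound, for all $x\in\tM$, the number of $\gamma$
with $d_{g_0}(x,\gamma x)\leq2R+4$.

By Proposition~\ref{prop:heat}(ii) and exhaustion, there are finitely many
bounded sets $B_l$, with $m(B_l)\leq C(n)$, such that
$\max_lP_11_{B_l}\geq0.9$ on $\Omega\cap\{\kappa\leq L\}$ outside a set of
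measure less than $1/(2D)$. Choose the partition so that each $B_l$ is a
union of sets $\gamma\Omega_i$. Let $|\cdot|_l$ be the norm of the
corresponding coordinates. Then $\int|\Phi|_l^2\leq m(B_l)$, and
$\max_l|\Psi|_l\geq0.9$ on the same part of $\Omega$.

Fix $\Theta$ as in Section~\ref{sec:trace}, with $(\gamma,i)$-coordinate
equal to $1$ on $B(\gamma o,R+2)$. Fix $A\geq\max\{A_0,2L\}$.

\step{Step 2: Smooth approximations.}
Take a lifted partition of unity $\{\xi_\alpha\}$ on $\tM$, with each member
supported in one sheet. Up to the action of $\Gamma$, only finitely many
$\xi_\alpha$ meet the support of a given $\chi_\gamma$. On the support of
such a $\xi_\alpha$, the function $\sqrt{k_{\gamma,i}}$ agrees with a
function $a\in V$ on $X$ that has bounded gradient and values in $[0,1]$. As
$\tau\to0$, we have $a^\tau\to a$ in $V$. The gradients $\nabla a^\tau$ stay
bounded, by Lemma~\ref{lem:semigroup}.

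Represent each $a^\tau\in\Dcal_0$ by smooth functions $a_j$ with values in
$[0,1]$ and bounded Laplacian. Define $\Phi_j$ equivariantly by replacing
$\sqrt{k_{\gamma,i}}$ with $\sum_\alpha\xi_\alpha a_j$, and define $\Psi_j$
by \eqref{eq:Psi}. As $\tau\to0$, the function
$\lim\sum_\alpha\xi_\alpha a_j$ converges in measure to
$\sqrt{k_{\gamma,i}}$. Since $\sum\nabla\xi_\alpha=0$, the field
$\lim\nabla\sum_\alpha\xi_\alpha a_j$ converges boundedly in measure to
$\nabla\sqrt{k_{\gamma,i}}$. This has three consequences.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Let $E_j\subset M$ be the complement of
\[
  \{|d\Psi_j|\leq C_1\}\cup\{|d\Psi_j|\leq L_0,\ \kappa_j\geq L_1\}.
\]
Then $\lim m_j(E_j)\to0$ as $\tau\to0$.
\item There is $L_2$, independent of $\tau$, such that
$\lim m_j\{|d\Psi_j|>L_2\}=0$.
\item Call $x\in M$ \emph{covered} if $|\Psi_j|_l\geq3/4$ at some lift of
$x$, for some $l$. For small $\tau$, and for $j$ in a set of the ultrafilter,
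the uncovered part of $\{\kappa_j\leq L\}$ has measure at most $1/D$, and
\[
  m_j\{x\in\tM:|\Psi_j(x)|_l\geq1/4\}\leq64\,m(B_l)+1\leq C(n).
\]
\end{enumerate}

\step{Step 3: The Jacobian.}
Put $\varphi=1-c\sum a_j^2$, where the sum runs over the finitely many
functions above. If $c=c(\tau)>0$ is small, then $\varphi\geq1/2$. By
\eqref{eq:weight} and Proposition~\ref{prop:sequence}(i), we may also arrange
that
\[
  \Sc_{g_j,\varphi^2m_j}\geq2\kappa_j-4n-3+8c\sum|\nabla a_j|^2 .
\]
Apply Proposition~\ref{prop:trace} to $(g_j,\varphi^2m_j)$ and $\Psi_j$.
Since $d\vol_{g_j}\leq e^{\kappa_j}dm_j$, we have
\[
  \Jcal\,d\vol_{g_j}\leq(Z-2\kappa_j)_+^n\,e^{\kappa_j}dm_j,
  \qquad Z:=4n+3-G-8c\sum|\nabla a_j|^2 .
\]

Off $E_j$, the choices of $L$, $L_1$ and $A$ show that this measure is at
most $C(n)\,dm_j$. They also show that it vanishes there unless
$\kappa_j\leq L$ and $|u-\Psi_j|<1/50$. On $\{|d\Psi_j|\leq L_2\}$, the
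function $Z$ has an upper bound independent of $\tau$ and $j$. Everywhere,
$Z$ has an upper bound independent of $j$, because
$|d\Psi_j|\leq C(1+\sum|\nabla a_j|)$ and $G\geq-C_0A^2|d\Psi_j|$. By (a) and
(b), we can make $\int_{E_j}\Jcal\,d\vol_{g_j}$ arbitrarily small by choosing
first $\tau$ and then $j$.

Let $D_1$ bound the number of nonzero coordinates of $\Theta$ at a point, and
put $\delta=1/(50D_1)$. Let $T$ replace each coordinate $y$ by
$(y-\delta)_+$. The map $u$ given by Proposition~\ref{prop:trace} satisfies
$\ip u\Theta\geq1/4$ and $|u|\leq8\sqrt{D_1}$. Hence $|Tu|\geq\delta$, and
$Tu$ has at most $D_2:=64D_1\delta^{-2}$ nonzero coordinates. Put
$\bar u=Tu/|Tu|$. Then $\Jac\bar u\leq\delta^{-n}\Jac u$. Where
$|u-\Psi_j|<1/50$, we have $\Jac\bar u\leq2^n\Jac u$ and
$|\bar u-\Psi_j|\leq1/10$.

The constants $\delta$ and $D_2$ do not depend on $\tau$, $j$ or $u$. We can
therefore arrange that
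\begin{equation}\label{eq:final}
  \Jac\bar u\,d\vol_{g_j}\leq C(n)1_S\,dm_j+\mu,
  \qquad S:=\{\kappa_j\leq L,\ |\bar u-\Psi_j|\leq1/10\},
\end{equation}
where the measure $\mu$ has mass less than
$\min\{D_2^{-2},\vol_{g_0}(M)\}$.

\step{Step 4: Unit balls.}
For $y\in\mathcal H$, put $O=\{x\in\tM:|\bar u(x)-y|\leq1/8\}$. Any two
values of $\bar u$ on $O$ have a common nonzero coordinate. Hence $O$
projects to $M$ with multiplicity at most $D_2^2$, and $\mu(O)\leq1$.

Let $O'$ be the part of $O$ above $S$. The set $\Psi_j(O')$ has diameter less
than $1/2$. If $O'$ contains a lift of a covered point, then a translate of
$O'$ lies in $\{|\Psi_j|_l\geq1/4\}$ for some $l$. Otherwise, $O'$ projects
into the uncovered part of $\{\kappa_j\leq L\}$. The multiplicity of this
projection is at most $D$, because any two values of $\Psi_j$ on $O'$ have a
common nonzero coordinate. In both cases, (c) gives $m_j(O')\leq C(n)$. By
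\eqref{eq:final},
\[
  \int_O\Jac\bar u\,d\vol_{g_j}\leq C(n),
  \qquad
  \int_M\Jac\bar u\,d\vol_{g_j}\leq C(n)\vol_{g_0}(M).
\]

Approximate $\bar u$, uniformly and in $W^{1,n}$, by a smooth equivariant map
$u'$. Put
\[
  \bar g:=100\ip{du'}{du'}+\eps g_0 .
\]
Each unit ball of $(\tM,\bar g)$ lies in one of the sets $O$. As
$u'\to\bar u$ and $\eps\to0$, the measure $d\vol_{\bar g}$ converges in
$L^1(M)$ to $10^n\Jac\bar u\,d\vol_{g_j}$. The multiplicities of the sets $O$
are uniformly bounded, so $\bar g$ has the required properties.

Finally, suppose that $m_j(M)\to0$. Apply Proposition~\ref{prop:trace} to
$(g_j,m_j)$ and $\Psi=\Phi^0$, with $\Theta$ and $A$ fixed. Then
$\Jcal\,d\vol_{g_j}\leq C\,dm_j$, with $C$ independent of $j$. For large $j$,
inequality \eqref{eq:final} holds with $S$ empty, and Step~4 applies.
\end{proof}

\subsection{Small volume}

We use two published theorems. Guth proved that there is $c_n>0$ with the
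following property \cite{Gu17}. If every ball of radius $R$ in a closed
Riemannian $n$-manifold has volume at most $c_nR^n$, then the manifold maps
to an $(n-1)$-dimensional polyhedron with fibers of diameter at most $R$. In
particular, it has an open cover of multiplicity at most $n$ by sets of
diameter less than $2R$.

Shalom and Tao proved that for each $d$ there is $k_0(d)$ with the following
property \cite{ST}. If $S$ is a finite symmetric subset of a group,
containing the identity, and $|S^k|\leq k^d$ for some $k\geq k_0(d)$, then
$S$ generates a virtually nilpotent group.

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
If $\sigma(M)>-\eps_n$, then Theorem~\ref{thm:main} gives a metric $\bar g$
of volume less than $C_n\eps_n^{n/2}$ whose lifted unit balls have volume at
most $C_n$. For this metric, put
\[
  r(x):=\sup\{r\leq1:B(x,r)\subset M\text{ is virtually nilpotent}\}.
\]
This function is positive and $1$-Lipschitz. Choose a smooth function
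$\hat r$ with $r/2\leq\hat r\leq r$, and put $\hat g=\hat r^{-2}\bar g$. The
$\hat g$-ball of radius $1/3$ about $x$ lies in the virtually nilpotent ball
$B(x,r(x)/2)$. On the latter ball, $\hat g\leq16r(x)^{-2}\bar g$.

If Guth's theorem applies to $\hat g$ with $R=1/10$, we obtain the required
cover. Otherwise there is a point $x$ such that $r=r(x)$ satisfies
\begin{equation}\label{eq:thick}
  \vol_{\bar g}B(x,r/2)\geq c(n)r^n .
\end{equation}
Then $r\leq C(n)\eps_n^{1/2}$, so we may assume $r<1/10$. The ball $B(x,2r)$
is not virtually nilpotent. The image of its fundamental group lies in the
group generated by
\[
  S:=\{\gamma\in\Gamma:d(\tilde x,\gamma\tilde x)\leq4r\},
\]
where $\tilde x$ is a lift of $x$.

Put $k=\lfloor1/(5r)\rfloor$. Lift $B(x,r/2)$ injectively to a Borel subset
of $B(\tilde x,r/2)$. Its translates under $S^k$ are disjoint and lie in
$B(\tilde x,1)$. By \eqref{eq:thick}, $|S^k|\leq C(n)k^n$. If $\eps_n$ is
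small enough, then $k\geq\max\{C(n),k_0(n+1)\}$. So $S$ generates a virtually
nilpotent group, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
Suppose that $\sigma(M)>-\eps_n$, and take the cover given by
Theorem~\ref{thm:gap}. An amenable open cover of multiplicity at most $n$
forces $\|M\|=0$ (see \cite[Section~3.1]{Gro82}). If $M$ is aspherical, it
forces all $L^2$-Betti numbers to vanish (see \cite[Theorem~C]{Sau}). A cover
of multiplicity at most $n$ by open sets whose fundamental groups have images
of polynomial growth forces the minimal volume entropy to vanish (see
\cite{BaS}).
\end{proof}

\section{Questions on the gap}

We have made no attempt to estimate $C_n$ or $\eps_n$. For K\"ahler surfaces
of positive simplicial volume, the scalar cost is at least $32\pi^2$.

\begin{problem}
Does every closed oriented four-manifold with $\|M\|>0$ satisfy
$\Acal_4(M)\geq32\pi^2$?
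\end{problem}

Theorem~\ref{thm:gap} does not assert that a small scalar cost must vanish.
It also gives only a vanishing statement for the minimal volume entropy
$\omega(M)$.

\begin{problem}
Is there a constant $c_n$ such that $\omega(M)^n\leq c_n\Acal_n(M)$ for every
closed $n$-manifold?
\end{problem}

\end{document}
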